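\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\ga}{\alpha}
\newcommand{\gd}{\delta}
\newcommand{\gD}{\Delta}
\newcommand{\gs}{\sigma}
\newcommand{\ve}{\varepsilon}
\newcommand{\mbq}{\mathbb{Q}}
\newcommand{\mbz}{\mathbb{Z}}
\newcommand{\mbf}{\mathbb{F}}
\newcommand{\mbc}{\mathbb{C}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator{\gal}{Gal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
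\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\im}{Im}

\title{A reciprocity obstruction to the Lang--Trotter model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
The Lang--Trotter conjecture on primes with a given Frobenius field $K$ comes from a model in which the angle of Frobenius is independent of its class in the division fields. We prove that, for every $K$, this independence fails in the main term for almost all elliptic curves in a large box. For example, the curve $Y^2=X^3-1728\gD_E$ has negative trace at about $74\%$ of the primes where $E$ has Frobenius field $\mbq(\sqrt{-3})$, while the model predicts $50\%$. We also give a Serre curve which misses an infinite family of locally admissible Frobenius discriminants, and two families of pairs of curves with conjugate Galois images but different average Lang--Trotter counts. All results are unconditional.
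\end{abstract}

\section{Introduction} \label{introduction}

Let $E$ be an elliptic curve over $\mbq$, given by an integral Weierstrass equation of discriminant $\gD_E$. For $p\nmid\gD_E$, write $E_p$ for its reduction and $a_p(E)=p+1-|E_p(\mbf_p)|$. The \emph{Frobenius field} at $p$ is $\mbq(\sqrt{a_p(E)^2-4p})$. Fix an imaginary quadratic field $K\subset\mbc$ of discriminant $-N$, and put
\[
\Pi_{E,K}(x):=\{p\le x : p\nmid 6N\gD_E,\ \text{the Frobenius field at $p$ is } K\}.
\]
\begin{conjecture} \label{langtrotter} (Lang--Trotter \cite[Part II]{lt})
If $E$ has no complex multiplication, then there is an explicit $C_{E,K}>0$ such that
\[
|\Pi_{E,K}(x)|\sim C_{E,K}\frac{\sqrt x}{\log x}\qquad\text{as } x\to\infty.
\]
\end{conjecture}
The constant comes from a model, recalled in Section \ref{theconstants}, which multiplies a Sato--Tate density by a Chebotarev density. Models of this type are tested by averaging. Let $\mc{C}=\mc{C}(x)$ be the set of elliptic curves $Y^2=X^3+uX+v$ with integers $|u|\le A(x)$ and $|v|\le B(x)$. For the companion conjecture on a fixed trace, the average over $\mc{C}$ was found by Fouvry and Murty \cite{fm} and by David and Pappalardi \cite{dp}. Jones \cite{jones} showed that their constant is the mean of the conjectured constants over Serre curves, and over all curves if Serre's uniformity question has a positive answer. For Frobenius fields, bounds on average are given in \cite{ss}, and an average form of Conjecture \ref{langtrotter} has been announced by Cojocaru, Iwaniec and Jones. The obstructions known to us in such problems over $\mbq$ (see \cite{lmr} for a recent study) come from the image of Galois, and so are built into the model.

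\begin{question} \label{question}
Does the Lang--Trotter model correctly describe the primes in $\Pi_{E,K}(x)$, at least on average over $E$?
\end{question}

We show that it does not, for any $K$. The failure is easiest to state for $K=\mbq(\sqrt{-3})$. The invariants $(c_4,c_6)$ of $E$ are a point on the Mordell curve
\[
M_E:\quad Y^2=X^3-1728\gD_E .
\]
Let $\pi_E^{\pm}(x)$ count the $p\in\Pi_{E,\mbq(\sqrt{-3})}(x)$ with $\pm a_p(M_E)>0$. For every $E$, the model gives $\pi_E^+$ and $\pi_E^-$ the same constant (Proposition \ref{modelprop}). Define
\[
\mf{S}_K:=\prod_{\ell\text{ inert in }K}\left(1+\frac{2\ell}{(\ell+1)(\ell^2-1)}\right).
\]
\begin{theorem} \label{mordellthm}
Let $\ve>0$ and $\min\{A,B\}\ge x^{1+\ve}$. Then, as $x\to\infty$,
\[
\frac1{|\mc{C}|}\sum_{E\in\mc{C}}\pi_E^{\pm}(x)\sim C^{\pm}\frac{\sqrt x}{\log x},\qquad
C^{\pm}=\frac{3\sqrt3}{4\pi}\,\mf{S}_{\mbq(\sqrt{-3})}\mp\frac1\pi .
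\]
Numerically, $C^+\approx0.34$ and $C^-\approx0.98$.
\end{theorem}

The cause is a reciprocity law which holds for every $E$ and $K$. Let $\chi$ be the quadratic character of $K$. We normalize the Weil pairing on a complex torus $\mbc/\Lambda$ by
\begin{equation} \label{weil}
e_N\left(\frac zN,\frac{z'}N\right)=\exp\left(\frac{2\pi i}{N}\cdot\frac{\im(\ol{z}z')}{\operatorname{area}(\mbc/\Lambda)}\right)\qquad(z,z'\in\Lambda).
\end{equation}
For $\gs\in\gal(K(E[N])/K)$ and $P\in E[N]$, write $e_N(P,\gs P)=e^{2\pi i k(P)/N}$. Let $\kappa(\gs)$ be the mean of $\chi(k(P))$ over the $P$ with $(k(P),N)=1$, or $0$ if there is no such $P$. Elements fixing $K$ satisfy $\chi(\det)=1$, so $\kappa$ is a class function.

\begin{theorem} \label{reciprocitythm}
Let $p\in\Pi_{E,K}(x)$, let $\ga\in K$ be either root of $T^2-a_p(E)T+p$, and let $m$ be the index in $\End(E_p)$ of the ring generated by Frobenius. Then
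\begin{equation} \label{law}
\kappa(\Frob_{(\ga)})\cdot\sgn(\im\ga)=\chi(m).
\end{equation}
\end{theorem}

Thus when $m=1$, the class of Frobenius in a fixed number field determines the half-plane containing $\ga$. Let $\pi^{\pm}_{E,K}(x)$ count the $p\in\Pi_{E,K}(x)$ for which the left side of \eqref{law} is $\pm1$. Again the model gives both signs the same constant.

\begin{theorem} \label{generalthm}
Let $K$ be any imaginary quadratic field, $\ve>0$ and $\min\{A,B\}\ge x^{1+\ve}$. Then, as $x\to\infty$,
\[
\frac1{|\mc{C}|}\sum_{E\in\mc{C}}\pi_{E,K}^{\pm}(x)\sim C_K^{\pm}\frac{\sqrt x}{\log x},\qquad
C_K^{\pm}=\frac{2(\mf{S}_K\pm1)}{\pi\sqrt N}.
\]
\end{theorem}

These averages reflect the behavior of a typical curve.

\begin{corollary} \label{almostall}
If $\min\{A,B\}\ge x^{2+\ve}$, then all but $o(|\mc{C}|)$ curves $E\in\mc{C}$ satisfy
\[
\pi_E^\pm(x)=(C^\pm+o(1))\frac{\sqrt x}{\log x}\quad\text{and}\quad \pi_{E,K}^\pm(x)=(C_K^\pm+o(1))\frac{\sqrt x}{\log x}.
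\]
\end{corollary}

For an individual curve, reciprocity can remove a family of primes entirely. Write $K_M$ for the ray class field of $K$ modulo $M$, and $L_M:=K_M(E[M])$.

\begin{theorem} \label{serrecurvethm}
Let $E$ be the curve $Y^2+Y=X^3+X^2-12X-21$ and let $K=\mbq(\sqrt{-3})$. Let $\mc{B}$ be the set of positive multiples of $67$ all of whose prime factors are $1$ modulo $3$. Then $E$ is a Serre curve, and the following hold.
\begin{enumerate}
\item[(a)] No good prime $p$ satisfies $a_p(E)^2-4p=-3b^2$ with $b\in\mc{B}$.
\item[(b)] Infinitely many $\ga=(a+b\sqrt{-3})/2$ with $b\in\mc{B}$ have prime norm $p$. For each of them and each $M$ prime to $p$, some element of $\gal(L_M/K)$ restricts to the Artin symbol of $(\ga)$ on $K_M$ and has characteristic polynomial $T^2-aT+p$ on $E[M]$.
\end{enumerate}
\end{theorem}

For two curves, even the total count is affected. Consider the pairs of nonsingular equations $Y^2=X^3+uX+v$ over $\mbf_p$ whose discriminants satisfy $\gD_1\in\gD_2^{\pm1}(\mbf_p^*)^6$. Let $P_p^{\pm}$ be the proportion of these pairs in which both curves have Frobenius field $\mbq(\sqrt{-3})$.

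\begin{theorem} \label{pairsthm}
The two families of pairs $\gD_1=t^6\gD_2$ and $\gD_1=t^6\gD_2^{-1}$ have generic Galois images which are conjugate in $GL_2(\hat\mbz)^2$. Nevertheless,
\[
\sum_{3<p\le x}P_p^{\pm}\ll\log\log x\qquad\text{and}\qquad\sum_{3<p\le x}(P_p^+-P_p^-)\sim\log\log x .
\]
\end{theorem}
Hence no constant computed from the Galois image and the Sato--Tate measure alone can be correct for both families.

We do not prove an asymptotic for any fixed curve, and we do not disprove Conjecture \ref{langtrotter}: the biases in Theorems \ref{mordellthm} and \ref{generalthm} cancel when the two signs are added. Lang and Trotter did not state conjectures for $\pi_E^\pm$ or $\pi_{E,K}^\pm$. What we refute is the independence hypothesis from which their constant is derived.

\section{Acknowledgments} \label{acknowledgments}

Several ideas used here are due to others. As a statement about one curve over $\mbf_p$, Theorem \ref{reciprocitythm} is a form of genus theory. It is close to the formulas for the sign of Frobenius in \cite{morain,rs} and to the symplectic criteria of Freitas and Kraus \cite{fk}. Our contribution is its effect on Frobenius distributions. The splitting \eqref{split} below is an elementary case of the stable and endoscopic terms of Labesse and Langlands \cite{ll}. A global sign of the same nature obstructs principal polarizations on abelian surfaces \cite{hmnr}, and Theorem \ref{serrecurvethm} is analogous to the failure of the local-global conjecture for Apollonian packings \cite{hkrs}. The averaging method follows \cite{fm,dp}.

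\section{The constants} \label{theconstants}

\begin{notation}
Let $\mc{O}$ be the ring of integers of $K$, with class number $h$ and with $w$ units, and let $\mc{O}_f$ be the order of conductor $f$. Let $\mc{P}$ be the set of $\ga\in\mc{O}$ whose norm is a prime $p\nmid6N$. For $\ga\in\mc{P}$ we always write
\[
\ga=\frac{a+bi\sqrt N}2=\sqrt p\,e^{i\theta},\qquad\text{so that}\quad b=2\sqrt{p/N}\,\sin\theta\ne0 .
\]
Put $\psi(n):=n\prod_{\ell\mid n}(1-\chi(\ell)/\ell)$. Implied constants may depend on $K$.
\end{notation}

By Hecke's equidistribution theorem \cite{hecke} and partial summation, for $\beta\in(\mc{O}/M)^*$ and any Riemann integrable function $F$ on the circle,
\begin{equation} \label{hecke}
\sum_{\substack{\ga\in\mc{P},\ p\le x\\ \ga\equiv\beta\bmod M}}\frac{F(\theta)}{\sqrt p}=\left(\frac{w}{\pi h\,|(\mc{O}/M)^*|}\int_0^{2\pi}F(\theta)\,d\theta+o(1)\right)\frac{\sqrt x}{\log x}.
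\end{equation}

\subsection{The Mordell curves}

Suppose that $K=\mbq(\sqrt{-3})$. For $\ga\in\mc{P}$, let $\ga_0$ be the associate of $\ga$ which is $1$ modulo $3$. By \cite[Ch.~18, Theorem 4]{ir}, the curve $Y^2=X^3+v$ over $\mbf_p$ has the Frobenius root
\begin{equation} \label{jzero}
\leg{4v}{\ga}_6^{-1}\ga_0 .
\end{equation}
Note that $-1728=(2\sqrt{-3})^6$. So for $\gd\in\mbf_p^*$, the trace $t(\gd)$ of $Y^2=X^3-1728\gd$ is
\begin{equation} \label{J}
t(\gd)=2\operatorname{Re}J(\gd,\ga),\qquad J(\gd,\ga):=\leg{4\gd}{\ga}_6^{-1}\ga_0=\leg{\gd}{p}\leg{4\gd}{\ga}_3\ga_0 .
\end{equation}
This trace is never zero. By cubic reciprocity $\leg{2}{\ga}_3\equiv\ga_0\bmod2$, so the unit $J(1,\ga)/\ga$ depends only on $\ga$ modulo $6$.

\subsection{The predicted constants}

We use the model of \cite[Part II]{lt} in the following form. Fix a level $M$ divisible by $6N\gD_E$ and a conjugacy class $\mc{K}\subset\gal(L_M/K)$. For $\ga\in\mc{P}$ prime to $M$, consider the event that $a_p(E)=a$ and $\Frob_{(\ga)}\in\mc{K}$. It is assigned the probability
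\begin{equation} \label{model}
\frac{|\sin\theta|}{\pi\sqrt p}\cdot F_M(\ga,\mc{K}).
\end{equation}
The first factor is the Sato--Tate density at $a$. To define the second, take the elements of $\gal(L_M/K)$ which restrict to the Artin symbol of $(\ga)$ on $K_M$. Then $F_M(\ga,\mc{K})$ is $M$ times the proportion of them which lie in $\mc{K}$ and have trace $a$ on $E[M]$. One sums \eqref{model} over $p\le x$, counting $\ga$ and $\ol\ga$ together once, takes the coefficient of $\sqrt x/\log x$, and lets $M$ grow. We need only that $F_M$ depends on $\ga$ modulo $M$, so other normalizations give the same conclusion.

\begin{proposition} \label{modelprop}
For every $E$ and every level $M$, the model assigns equal constants to $\pi_E^+$ and $\pi_E^-$, and equal constants to $\pi_{E,K}^+$ and $\pi_{E,K}^-$.
\end{proposition}
\begin{proof}
By \eqref{J} and sextic reciprocity, $\sgn a_p(M_E)=\sgn\cos(\theta+\phi)$, where $\phi$ depends only on $\ga$ modulo a fixed integer. The left side of \eqref{law} is $\kappa(\mc{K})\sgn\sin\theta$. Both expressions change sign under $\theta\mapsto\theta+\pi$, and $|\sin\theta|$ does not. So by \eqref{hecke}, the sum of \eqref{model} against either one is $o(\sqrt x/\log x)$ in each residue class.
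\end{proof}

\subsection{The average constants}

From now on, an \emph{equation} over $\mbf_p$ means a nonsingular equation $Y^2=X^3+uX+v$. If it has a Frobenius root $\ga\in\mc{P}$, then it is ordinary, and its endomorphism ring is $\mc{O}_f$ with $|b|=fm$. Here $m$ is the index of Theorem \ref{reciprocitythm}. By Deuring's theorem and the class number formula for orders (see \cite[\S\S7, 14]{cox}), for each $f\mid b$ the number of equations with trace $a$ and ring $\mc{O}_f$ is
\begin{equation} \label{deuring}
(p-1)\frac{h(\mc{O}_f)}{|\mc{O}_f^*|}=(p-1)\frac hw\,\psi(f).
\end{equation}
Each trace belongs to two elements of $\mc{P}$. Sums over equations with Frobenius field $K$, weighted by $p^{-2}$, therefore take the form
\[
S(F,g;x):=\sum_{\ga\in\mc{P},\ p\le x}\frac{p-1}{p^2}\cdot\frac h{2w}\,F(\theta)\sum_{m\mid b}g(\ga,m)\,\psi(|b|/m).
\]

\begin{lemma} \label{meanvalue}
Let $F$ be Riemann integrable. Let $g$ be bounded and depend on $\ga$ only modulo a fixed integer. Then there is a number $\mf{M}(g)$, independent of $F$, such that
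\[
S(F,g;x)=\left(\frac{\mf{M}(g)}{\pi\sqrt N}\int_0^{2\pi}F(\theta)|\sin\theta|\,d\theta+o(1)\right)\frac{\sqrt x}{\log x}.
\]
For the functions $g=\chi(m)$, $\chi(m)^2$ and $1$, we have
\begin{equation} \label{means}
\mf{M}(\chi)=1,\qquad\mf{M}(\chi^2)=\mf{S}_K,\qquad\mf{M}(1)=\mf{S}_K\prod_{\ell\mid N}(1-\ell^{-2})^{-1}.
\end{equation}
\end{lemma}
\begin{proof}
The condition $n\mid b$ says that $\ga$ is congruent to a rational integer modulo $n$. It holds for a proportion $1/\psi(n)$ of the classes in $(\mc{O}/n)^*$. Uniformly in $n$, we have
\begin{equation} \label{sieve}
|\{\ga\in\mc{P}:p\le x,\ n\mid b\}|\ll\frac x{\sqrt n\,\log x}.
\end{equation}
Indeed, for $n\le\log^2x$ the Brun--Titchmarsh inequality in $\mc{O}$ \cite{huxley} bounds the left side by $O(x/(\psi(n)\log x))$. For larger $n$, counting all pairs $(a,b)$ with $b\neq0$ bounds it by $O(x/n)$.

Now expand
\begin{equation} \label{expand}
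\sum_{m\mid b}g(\ga,m)\psi(|b|/m)=2\sqrt{p/N}\,|\sin\theta|\sum_{md\mid b}g(\ga,m)\frac{\mu(d)\chi(d)}{md}.
\end{equation}
By \eqref{sieve} and partial summation, the terms with $md>Z$ contribute
\[
\ll\frac{\sqrt x}{\log x}\sum_{n>Z}\frac{\tau(n)}{n^{3/2}}
\]
to $S(F,g;x)$. We apply \eqref{hecke} to each remaining term and then let $Z\to\infty$. This gives the asymptotic, where $\mf{M}(g)$ is the sum over $m$ and $d$ of $\mu(d)\chi(d)/(md)$ times the mean of $g(\ga,m)1_{md\mid b}$ over invertible residue classes.

If $g$ depends on $m$ alone, then
\[
\mf{M}(g)=\sum_{n\ge1}\frac{(g*\mu\chi)(n)}{n\psi(n)}.
\]
The convolution $\chi*\mu\chi$ is supported at $n=1$. For $k\ge1$, the value $(1*\mu\chi)(\ell^k)$ is $1-\chi(\ell)$. The value $(\chi^2*\mu\chi)(\ell^k)$ is the same if $\ell\nmid N$, and is $0$ if $\ell\mid N$. Summing the geometric series gives \eqref{means}.
\end{proof}

\begin{lemma} \label{box}
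For each $p>3$ let $\Omega_p$ be a set of equations over $\mbf_p$. Suppose that $W:=\sum_{p\le x}|\Omega_p|/p^2\to\infty$, and let $X(E)$ count the $p\le x$ with $E_p\in\Omega_p$. If $\min\{A,B\}\ge x^{1+\ve}$, then the mean of $X$ over $\mc{C}$ is $(1+o(1))W$. If $\min\{A,B\}\ge x^{2+\ve}$, then the mean of $(X-W)^2$ is $o(W^2)$.
\end{lemma}
\begin{proof}
A residue class of pairs $(u,v)$ modulo $q\le\min\{A,B\}$ contains a proportion $q^{-2}(1+O(q/A+q/B))$ of the box. The singular pairs form a proportion $O(1/B)$ and reduce into no $\Omega_p$. Taking $q=p$ gives the first claim. Taking also $q=pp'$ shows that the mean of $X^2$ is $W^2(1+O(x^{-\ve}))+O(W)$, which gives the second.
\end{proof}

We prove Theorems \ref{reciprocitythm} and \ref{generalthm} in Section \ref{reciprocity}, and Theorem \ref{serrecurvethm} in Section \ref{serrecurves}. Theorems \ref{mordellthm} and \ref{pairsthm} are deduced in Section \ref{mordell} from an exact identity at each prime.

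\section{The reciprocity law} \label{reciprocity}

\noindent\emph{Proof of Theorem \ref{reciprocitythm}.}
Fix a place $\mf{P}$ of $\ol\mbq\subset\mbc$ above $(\ga)$, and let $\gs$ be its Frobenius element in $\gal(K(E[N])/K)$. Write $\End(E_p)\simeq\mc{O}_f$. By Deuring's lifting theorem \cite[Ch.~13]{lang}, there is a curve $E'$ over $\ol\mbq$ with $\End(E')=\mc{O}_f$ whose reduction at $\mf{P}$ is isomorphic to $E_p$ over $\ol\mbf_p$, and reduction is an isomorphism on endomorphism rings. Write $E'(\mbc)=\mbc/\mf{a}$, where $\mf{a}$ is an invertible ideal of $\mc{O}_f$, and let $\mc{O}_f$ act by multiplication.

The element of $\mc{O}_f$ which reduces to Frobenius is $\ga$ or $\ol\ga$. It lies in $\mf{P}$, since Frobenius kills differentials. As $p\nmid a$, we have $\ol\ga\notin\mf{P}$, so this element is $\ga$. Reduction at $\mf{P}$ is injective on $N$-torsion and on $N$-th roots of unity, and it respects Weil pairings. We obtain an isomorphism
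\[
E[N]\simeq N^{-1}\mf{a}/\mf{a}
\]
which preserves $e_N$ and carries $\gs$ to multiplication by $\ga$.

Let $P$ correspond to $z/N$, with $0\neq z\in\mf{a}$. The area of $\mbc/\mf{a}$ is $[\mc{O}_f:\mf{a}]f\sqrt N/2$, and $\im(\ol z\ga z)=|z|^2b\sqrt N/2$. So \eqref{weil} gives
\[
k(P)\equiv n(z)\cdot\frac bf\bmod N,\qquad n(z):=\frac{|z|^2}{[\mc{O}_f:\mf{a}]}.
\]
Here $b/f=m\sgn b$. If $(m,N)>1$, then both sides of \eqref{law} vanish. Suppose that $(m,N)=1$. The quadratic form $n(z)$ is primitive, so it takes values prime to $N$. Each such value is the norm of the integral ideal $z(\mf{a}\mc{O})^{-1}$ of $\mc{O}$, and hence $\chi(n(z))=1$. Since $\chi(-1)=-1$, every $P$ with $(k(P),N)=1$ has $\chi(k(P))=\chi(m)\sgn b$. This is \eqref{law}. \hfill$\Box$\\

\noindent\emph{Proof of Theorem \ref{generalthm}.}
By Theorem \ref{reciprocitythm}, we may apply Lemma \ref{box} to the equations with Frobenius field $K$ and $\chi(m)=\pm1$. For these, $W=S(1,(\chi^2\pm\chi)/2;x)$. By Lemma \ref{meanvalue},
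\[
W\sim\frac4{\pi\sqrt N}\cdot\frac{\mf{S}_K\pm1}2\cdot\frac{\sqrt x}{\log x},
\]
as required. \hfill$\Box$\\

For $K=\mbq(\sqrt{-3})$ we will track the same phenomenon through discriminants, using two known facts.

\begin{lemma} \label{coates}
Let $p$ and $\ell$ be distinct primes greater than $3$. If $E\to E'$ is an isogeny of degree $\ell$ over $\mbf_p$, then $\gD_E^\ell/\gD_{E'}$ is a twelfth power in $\mbf_p$.
\end{lemma}
\begin{proof}
Over a field of characteristic zero this is a theorem of Coates \cite[Theorem 1.1]{dd}. Lift $E$ to $\mbz_p$. The kernel lifts because $E[\ell]$ is \'etale, and the quotient is a lift of $E'$. Both discriminants are units, so we may apply the theorem over $\mbq_p$ and reduce.
\end{proof}

\begin{lemma} \label{residues}
Let $E$ be an elliptic curve over $\mbf_p$, with $p\equiv1\bmod3$. Then $\gD_E$ is a square if and only if Frobenius permutes the points of order $2$ evenly. It is a cube if and only if Frobenius has order prime to $3$ on $E[3]$. If the Frobenius field is $\mbq(\sqrt{-3})$, then
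\[
\gD_E\text{ is a non-square}\iff 2\mid b\text{ and }2\nmid m,\qquad \gD_E\text{ is a cube}\iff3\mid m .
\]
\end{lemma}
\begin{proof}
For the first two statements see \cite[\S5.3]{serre}. Frobenius is scalar on $E[\ell]$ exactly when $\ell\mid m$ \cite{dt}. If $b$ is odd then so is $a$, and Frobenius has order $3$ on $E[2]$. If $b$ is even it is unipotent on $E[2]$. On $E[3]$ it always has a repeated eigenvalue, since $3\mid a^2-4p$. The two equivalences follow.
\end{proof}

\section{A Serre curve} \label{serrecurves}

In this section we prove Theorem \ref{serrecurvethm}. The curve has $\gD_E=-67$ and no rational isogeny of prime degree; it is the only curve in the class 67A of \cite{cremona}.

Let $\ga=(a+b\sqrt{-3})/2$ have prime norm $p$, with $b\in\mc{B}$. Then $p\ge3b^2/4>b$. Write $\ga=\pm\zeta\ga_0$ with $\zeta^3=1$. Since $3\nmid b$, we have $\zeta\ne1$. Since $\ga$ is congruent to a rational integer modulo $67$, we have $\leg{\ga}{67}_3=1$. At each of the two primes above $67$, the cubic symbol of $\zeta$ is $\zeta^{22}$. Cubic reciprocity therefore gives
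\begin{equation} \label{sixtyseven}
\leg{\gD_E}{\ga}_3=\leg{\ga_0}{67}_3=\zeta^{-44}=\zeta .
\end{equation}

\noindent\emph{Proof of (a).}
Suppose that $a_p(E)=a$, and let $\End(E_p)=\mc{O}_f$. There is an isogeny of degree $f$ over $\mbf_p$ from $E_p$ to a curve $E_0$ with endomorphism ring $\mc{O}$. It is a composite of isogenies over $\mbf_p$ of prime degrees dividing $b$, and these primes are $1$ modulo $3$. By Lemma \ref{coates}, $\gD_E/\gD_{E_0}$ is a cube in $\mbf_p$.

The curve $E_0$ has an equation $Y^2=X^3+v$. Its Frobenius root \eqref{jzero} generates $(\ga)$, so it equals $\ga$. Hence $\leg{4v}{\ga}_3=\zeta^{-2}=\zeta$. Since $\gD_{E_0}=-27(4v)^2$, we find that $\leg{\gD_E}{\ga}_3=\zeta^2$. This contradicts \eqref{sixtyseven}. \hfill$\Box$\\

\noindent\emph{Proof that $E$ is a Serre curve.}
Let $q$ be a prime, $8$ or $9$, and let $\ell$ be the prime dividing $q$. The $j$-invariant has a simple pole at $67$. By Tate's uniformization, the image of Galois on $E[q]$ contains a transvection which is nontrivial modulo $\ell$. As $E[\ell]$ is irreducible, some conjugate of it in the image fixes a different line modulo $\ell$. In a suitable basis these are an upper and a lower elementary matrix with unit entries, and they generate $SL_2(\mbz/q\mbz)$. So the image is $GL_2(\mbz/q\mbz)$.

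By \cite[Lemma 5]{jonessc}, a curve with this property is a Serre curve, provided that a prime greater than $3$ divides the square-free part of its discriminant. Thus the image of Galois in $GL_2(\hat\mbz)$ is
\[
G=\left\{g:\epsilon(g)=\leg{-67}{\det g}\right\},
\]
where $\epsilon$ is the sign character of $GL_2(\mbz/2\mbz)\simeq S_3$. \hfill$\Box$\\

\noindent\emph{Proof of (b).}
Lam, Schindler and Xiao \cite{lsx} prove that, barring local obstructions, a primitive positive definite binary form takes infinitely many prime values with one variable a prime in a given reduced residue class. We apply this to $y^2+67\ell y+(67\ell)^2$, with $\ell\equiv1\bmod3$, and get infinitely many $\ga$ with $b=67\ell$.

Let $c:SL_2(\mbz/3\mbz)\to\mbz/3\mbz$ be the abelianization. Its kernel consists of the elements of order prime to $3$. Let $G_K\subset G$ be the image of $\gal(\ol\mbq/K)$, and let $H$ be its closed commutator subgroup, which is the image of $\gal(\ol\mbq/K^{\mathrm{ab}})$. The group $G_K$ contains $SL_2(\mbz_\ell)$ for each odd $\ell$. It also contains each element of $GL_2(\mbz_2)$, multiplied by a suitable diagonal matrix at $67$. The commutator subgroups of $GL_2(\mbz_2)$, of $SL_2(\mbz_3)$ and of $SL_2(\mbz_\ell)$ for $\ell\geq5$ are respectively $SL_2(\mbz_2)\cap\ker\epsilon$, $\ker c$ and $SL_2(\mbz_\ell)$. Hence
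\begin{equation} \label{commutator}
H\supseteq\{g\in SL_2(\hat\mbz):\epsilon(g)=1,\ c(g)=0\}.
\end{equation}

We may assume that $6\mid M$. Let $\gamma_0\in GL_2(\mbz/M\mbz)$ be the image of a Frobenius element at $(\ga)$, and let $\gamma$ be the companion matrix of $T^2-aT+p$. Both have determinant $p$. Since $a$ is odd, $\epsilon(\gamma)=1$. Since $4p\equiv a^2\bmod67$, also $\epsilon(\gamma_0)=\leg{p}{67}=1$.

Modulo $3$, the matrix $\gamma$ is non-scalar with a repeated eigenvalue, so $c(\gamma)\ne0$. By \eqref{sixtyseven} and Lemma \ref{residues}, $c(\gamma_0)\ne0$. Conjugation by $\operatorname{diag}(1,-1)$ negates $c$, so after conjugating $\gamma$ if necessary we have $c(\gamma)=c(\gamma_0)$. Now \eqref{commutator} shows that $\gamma\in\gamma_0H$ modulo $M$. Multiplying the Frobenius element by an element of $\gal(\ol\mbq/K^{\mathrm{ab}})$ does not change it on $K_M$, and (b) follows. \hfill$\Box$

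\section{The average over the Mordell curves} \label{mordell}

In this section $K=\mbq(\sqrt{-3})$. Only primes $p\equiv1\bmod3$ contribute. For $\gd\in\mbf_p^*$, let $n(\gd)$ be the number of equations over $\mbf_p$ with discriminant $\gd$ and Frobenius field $K$.

\subsection{An exact identity}

\begin{proposition} \label{identity}
For every prime $p\equiv1\bmod3$ and every $\gd\in\mbf_p^*$,
\[
n(\gd)-n(\gd^{-1})=t(\gd^{-1})-t(\gd).
\]
\end{proposition}
\begin{proof}
The map $(u,v)\mapsto(-48u,-864v)$ identifies the equations of discriminant $\gd$ with the affine points of $Y^2=X^3-1728\gd$. So there are $p-t(\gd)$ of them. Let $n'(\gd)$ count those whose Frobenius field is not $K$. It suffices to prove that $n'(\gd)=n'(\gd^{-1})$.

The quadratic twist $(u,v)\mapsto(\lambda^2u,\lambda^3v)$ preserves the Frobenius field and multiplies the discriminant by $\lambda^6$. Thus $n$ and $n'$ are constant on the cosets of $(\mbf_p^*)^6$.

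Fix a trace $a$, possibly zero, with $K'=\mbq(\sqrt{a^2-4p})\ne K$. Choose a prime $\ell\nmid 2p(a^2-4p)$ which splits in $K'$ and is inert in $K$. Then $\ell\equiv5\bmod6$, and $T^2-aT+p$ has two distinct roots $r,r'$ modulo $\ell$. Send each curve of trace $a$ to its quotient by the $r$-eigenspace of Frobenius on the $\ell$-torsion. This permutes the $\mbf_p$-isomorphism classes of trace $a$, since the same construction with $r'$ is an inverse. Automorphisms over $\mbf_p$ preserve the eigenspaces and descend to the quotients, so the permutation preserves $|\Aut|$. It therefore preserves the number $(p-1)/|\Aut|$ of equations in a class.

By Lemma \ref{coates}, the permutation inverts the discriminant modulo sixth powers. So equally many equations of trace $a$ have discriminant in $\gd(\mbf_p^*)^6$ and in $\gd^{-1}(\mbf_p^*)^6$. Summing over $a$ gives $n'(\gd)=n'(\gd^{-1})$.
\end{proof}

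For instance, if $p=7$ and $\gd=1,\dots,6$, then $t(\gd)=-4,-1,-5,5,1,4$ and $n(\gd)=2,8,6,2,0,0$.

For each $p$, choose $\ga$ of norm $p$ and write $J(1,\ga)=\sqrt p\,e^{i\vartheta_p}$. The angle $\vartheta_p$ is well defined up to sign. By \eqref{J},
\begin{equation} \label{angles}
t(\gd)=2\sqrt p\cos(\vartheta_p+\phi),\qquad t(\gd^{-1})=2\sqrt p\cos(\vartheta_p-\phi),
\end{equation}
where $\phi$ takes each of the values $0,\pi/3,\dots,5\pi/3$ for $(p-1)/6$ values of $\gd$. There are twelve $\ga$ of norm $p$, and $J(1,\ga)/\ga$ depends only on $\ga$ modulo $6$. So \eqref{hecke} shows that, for even Riemann integrable $F$,
\begin{equation} \label{heckep}
\sum_{\substack{p\le x\\p\equiv1\bmod3}}\frac{F(\vartheta_p)}{\sqrt p}=\left(\frac1{2\pi}\int_0^{2\pi}F(\vartheta)\,d\vartheta+o(1)\right)\frac{\sqrt x}{\log x}.
\end{equation}

\subsection{Averaging the signs}

\noindent\emph{Proof of Theorem \ref{mordellthm}.}
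By Lemma \ref{meanvalue},
\[
\sum_{p\le x}\frac1{p^2}\sum_\gd n(\gd)=S(1,1;x)\sim\frac4{\pi\sqrt3}\cdot\frac98\,\mf{S}_K\frac{\sqrt x}{\log x}=(C^++C^-)\frac{\sqrt x}{\log x}.
\]
In view of Lemma \ref{box}, it remains to prove that
\begin{equation} \label{signsum}
\sum_{p\le x}\frac1{p^2}\sum_\gd n(\gd)\sgn t(\gd)\sim-\frac2\pi\cdot\frac{\sqrt x}{\log x}.
\end{equation}
By Proposition \ref{identity},
\begin{equation} \label{split}
n(\gd)=\frac{n(\gd)+n(\gd^{-1})}2+\frac{t(\gd^{-1})-t(\gd)}2 .
\end{equation}
Let $S_1$ and $S_2$ be the contributions of these two terms to \eqref{signsum}.

We have
\[
S_1=\sum_{p\le x}\frac1{p^2}\sum_E\frac{\sgn t(\gD_E)+\sgn t(\gD_E^{-1})}2,
\]
where $E$ runs over the equations over $\mbf_p$ with Frobenius field $K$. Let $E$ have Frobenius root $\ga$ and index $m$. By Lemma \ref{residues}, the symbol $\leg{\gD_E}{p}$ depends only on $m$ and on $\ga$ modulo $2$. The two symbols $\leg{\gD_E}{\ga}_3^{\pm1}$ both equal $1$ if $3\mid m$, and otherwise they are the two primitive cube roots of unity. By \eqref{J}, the \emph{unordered} pair of units $J(\gD_E^{\pm1},\ga)/\ga$ therefore depends only on $m$ and on $\ga$ modulo $6$. Let $g_\xi(\ga,m)$ be half the multiplicity of the unit $\xi$ in this pair. Then
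\[
S_1=\sum_{\xi^6=1}S(F_\xi,g_\xi;x),\qquad F_\xi(\theta):=\sgn\cos(\theta+\arg\xi).
\]
Since $F_\xi(\theta+\pi)=-F_\xi(\theta)$, Lemma \ref{meanvalue} gives $S_1=o(\sqrt x/\log x)$.

By \eqref{angles},
\[
S_2=\sum_{\substack{p\le x\\p\equiv1\bmod3}}\left(1-\frac1p\right)\frac{F(\vartheta_p)}{\sqrt p},
\]
where
\[
F(\vartheta):=\frac16\sum_\phi\bigl(\cos(\vartheta-\phi)-\cos(\vartheta+\phi)\bigr)\sgn\cos(\vartheta+\phi).
\]
This function is even, and its mean over the circle is
\[
\frac16\sum_\phi\frac2\pi(\cos2\phi-1)=-\frac2\pi .
\]
Now \eqref{heckep} gives \eqref{signsum}. \hfill$\Box$\\

Corollary \ref{almostall} follows from the second part of Lemma \ref{box} and Chebyshev's inequality, applied to the sets $\Omega_p$ used for Theorems \ref{mordellthm} and \ref{generalthm}.

\subsection{Averaging over pairs}

\noindent\emph{Proof of Theorem \ref{pairsthm}.}
The generic pair of Weierstrass equations over $\mbq$ has Galois image $\{(g_1,g_2):\det g_1=\det g_2\}$. The sixth roots of the discriminant lie in the $6$-division field \cite[\S5.3]{serre}. Label them by $\mbz/6\mbz$, using one root and the powers of a primitive sixth root of unity. Then $g\in GL_2(\hat\mbz)$ acts on the labels by $k\mapsto(\det g)k+\nu(g)$, and every affine map occurs. The family $\gD_1=t^6\gD_2^{\pm1}$ is obtained by adjoining $t$, so its generic image is the stabilizer of $t$, namely
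\[
\{(g_1,g_2):\det g_1=\det g_2,\ \nu(g_1)=\pm\nu(g_2)\}.
\]
Conjugating $g_2$ by an element which acts as $k\mapsto-k$ negates $\nu(g_2)$. So the two groups are conjugate.

Since $n$ and $t(\cdot)$ are constant on the cosets of $(\mbf_p^*)^6$, we have
\[
P_p^\pm=\frac{\sum_\gd n(\gd)n(\gd^{\pm1})}{\sum_\gd(p-t(\gd))(p-t(\gd^{\pm1}))}=\frac{1+O(p^{-1/2})}{p^3}\sum_\gd n(\gd)n(\gd^{\pm1}).
\]
For the same reason, $n(\gd)\le\frac6{p-1}\sum_{\gd'}n(\gd')$. So \eqref{deuring} and \eqref{expand} give
\[
P_p^\pm\ll\frac1p\sum_{\ga\ol\ga=p}\ \sum_{d_1\mid b,\ d_2\mid b}\frac{\tau(d_1)\tau(d_2)}{d_1d_2}.
\]
We apply \eqref{sieve} to the least common multiple of $d_1$ and $d_2$, which is at least $\sqrt{d_1d_2}$. By partial summation,
\[
\sum_{p\le x}P_p^\pm\ll\left(\sum_{d\ge1}\frac{\tau(d)}{d^{5/4}}\right)^2\log\log x\ll\log\log x .
\]
In particular $\sum_pP_p^\pm p^{-1/2}$ converges, so the factors $1+O(p^{-1/2})$ change our sums by $O(1)$.

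Finally, Proposition \ref{identity} and \eqref{angles} give
\[
\sum_\gd n(\gd)^2-\sum_\gd n(\gd)n(\gd^{-1})=\frac12\sum_\gd\bigl(t(\gd)-t(\gd^{-1})\bigr)^2=4p(p-1)\sin^2\vartheta_p .
\]
By \eqref{heckep} and partial summation,
\[
\sum_{3<p\le x}(P_p^+-P_p^-)=\sum_{\substack{p\le x\\p\equiv1\bmod3}}\frac{4\sin^2\vartheta_p}p+O(1)\sim\log\log x,
\]
which completes the proof. \hfill$\Box$

\end{document}
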